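\documentclass[reqno]{amsart}
\usepackage{fullpage,parskip,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{CorB}{Corollary B}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathcal{H}}\newcommand{\Kc}{\mathcal{K}}\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}\newcommand{\D}{\mathscr{D}}\newcommand{\Ga}{\mathscr{G}}
\newcommand{\sa}{\mathsf{a}}\newcommand{\sff}{\mathsf{f}}\newcommand{\sm}{\mathsf{m}}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\ty}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\Ad}{Ad}

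\title{Locally compact quantum groups of type $SU(k+1,k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\geq1$, $n\geq3$ and $q=e^{\pi i/n}$. We construct a locally compact quantum group which integrates the Borel part of the quantized enveloping algebra of $\mathfrak{su}(k+1,k)$, taken with a fixed diagonal twist. Its Drinfeld double, divided by a central subgroup, is an analytic quantization of $SU(k+1,k)$. The real rank $k$ is arbitrary, no positivity condition is imposed, and no generators are added. The main tools are a unitary matrix-valued quantum dilogarithm and a unitary braid move for the non-reduced root system $BC_2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our goal is the following result. For $1\leq i\leq 2k$ put $\bar\imath=2k+1-i$. Let $U_q(\mathfrak b)$ be the Borel part of $U_q(\mathfrak{sl}_{2k+1})$, with the twist specified in Section \ref{SecStat} and the $*$-structure $E_i^*=E_{\bar\imath}$, $K_i^*=K_{\bar\imath}$.

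\begin{ThmA}
Let $k\geq1$, $n\geq3$ and $q=e^{\pi i/n}$. There is a locally compact quantum group $(M,\Delta)$, with $M\subseteq\mathcal B(\Hs)$ generated by affiliated closed operators $E_i=E_{\bar\imath}^*$ and $K_i=K_{\bar\imath}^*$, which has the following properties.
\begin{enumerate}
\item Writing $\dotplus$ for the closure of the operator sum,
\[
\Delta(K_i)=K_i\otimes K_i,\qquad \Delta(E_i)=E_i\otimes1\dotplus K_i\otimes E_i .
\]
\item The generators have a common invariant core, on which they define a $*$-representation of $U_q(\mathfrak b)$. Every polynomial relation between the $E_i$ on this core also holds in the small quantum group.
\item The dual $(\widehat M,\widehat\Delta)$ is generated by operators $F_i=F_{\bar\imath}^*$ and $L_i=L_{\bar\imath}^*$ on $\Hs$ with
\[
\widehat\Delta(L_i)=L_i\otimes L_i,\qquad \widehat\Delta(F_i)=F_i\otimes L_i\dotplus1\otimes F_i .
\]
For each $j$, the relations $E_iF_j-F_jE_i=\delta_{ij}(q-q^{-1})L_j$ hold on a common invariant core.
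\end{enumerate}
\end{ThmA}

By (2) and \cite[Section 6]{AS02}, all relations of degree less than $n$ between the $E_i$ follow from the Serre relations. So the representation becomes faithful on this part in the limit $n\to\infty$.

\begin{CorB}
The Drinfeld double of $(M,\Delta)$ has a closed central subgroup $\mathcal Z$, formed by those elements of its two Cartan parts which act trivially on the $E_i$. The quotient by $\mathcal Z$ is a locally compact quantum group, which we call quantum $SU(k+1,k)$.
\end{CorB}

\subsection*{Real semisimple groups as locally compact quantum groups}

Each real form of a simple Lie algebra gives a $*$-structure on the quantized enveloping algebra \cite{Twi92}. It is a long-standing problem to decide which of these Hopf $*$-algebras come from locally compact quantum groups in the sense of \cite{KV03}. Compact groups do, and complex groups are obtained as their doubles \cite{PW90}.

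For the other real forms, the coproduct of a generator may fail to have a suitable closed extension. This happens for $SU(1,1)$ at real $q$ \cite{Wor91}, and Koelink and Kustermans overcame it by passing to a two-fold extension of the group \cite{KK03}. In higher rank, \cite{DC24} quantizes the convolution algebras of real semisimple groups, but not as quantum groups. For split groups of classical type, locally compact quantum groups were constructed in \cite{DCSSV25,DCJM26}. These quantize the totally positive semigroup rather than the group. We know of no construction in the literature of a locally compact quantum group of Drinfeld--Jimbo type for any $SU(r,s)$ with $r,s\geq1$ and $r+s\geq3$. We solve this existence problem whenever $|r-s|=1$.

\subsection*{The groups $SU(k+1,k)$}

These groups are quasi-split, with Cartan subgroup $(\C^\times)^k$ and restricted root system $BC_k$. The first $k-1$ simple root subgroups are copies of $\C$. The last one is the Heisenberg group $\{(x,z)\in\C^2\mid |x|^2=z+\bar z\}$. We replace each copy of $\C$ by $2n$ rays, as in the quantum `$az+b$'-group \cite{Wor01}. In the Heisenberg group, we replace each sphere $|z|=\mathrm{const}$ by $M_n(\C)$.

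The word `quantization' is meant as in \cite{DCJM26}: the Borel Hopf $*$-algebra is integrated, and the whole group is defined through the double. We prove no statement on classical limits, and we do not distinguish between locally isomorphic forms of the group.

\subsection*{New results and earlier work}

\begin{itemize}
\item We write the root operators as sums in a Feigin realization \cite{Ber96}, obtain dual operators by moving a given letter to the front of a word, and multiply quantum exponentials into a unitary which implements $\Delta$. This scheme is due to \cite{DCJM26}, with algebraic precursors in \cite{Ip18}. It relies there on form sums of positive operators.
\item Our generators are not positive, and $E_k$ is even nilpotent. We replace form sums by Lemma \ref{LemClosure}, which turns formal identities into identities of closed operators. Contour shifts on Gaussian vectors are used for a related purpose in \cite{Gon08}.
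\item For the Heisenberg root we obtain a unitary matrix-valued quantum exponential. Formally it is the $R$-matrix of type $A_2$ \cite{KT91}, evaluated in two finite-dimensional $q$-oscillators \cite{Mac89}.
\item The passage to higher rank rests on a braid move of type $BC_2$. Like the move of type $B_2$ in \cite{DCJM26}, it has three factors.
\item Proving modularity one letter at a time is an idea of \cite{DCSSV25}. The formula for the Haar weight goes back to \cite{VD01,Wor03}, in the form given to it in \cite{DCSSV25,DCJM26}.
\end{itemize}

\subsection*{Plan of the paper}

The \emph{first section} defines the operators. The \emph{second} and \emph{third} sections treat closures and quantum exponentials. The \emph{fourth section} constructs the braid moves, and the \emph{fifth} determines $M$. The coproduct, the Haar weights and the double follow in the \emph{sixth}, \emph{seventh} and \emph{eighth} sections. The \emph{ninth} lists some questions. The \emph{appendix} proves modularity for the Heisenberg root.

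\subsection*{Conventions}

We put $h=\pi/n$, $q^s=e^{ihs}$ for $s\in\C$, and $\nu=(n-1)/2$. Inner products are antilinear in the first variable, and $\omega_{\xi,\eta}(x)=\langle\xi,x\eta\rangle$. A locally compact quantum group is a von Neumann algebra with a normal unital coassociative coproduct, which has a left and a right invariant normal semifinite faithful weight. It suffices to check invariance on positive elements of finite weight \cite{KV03}.

\section{Statement of the main results}\label{SecStat}

For $i,j\leq k$ define $\epsilon_{ij}=(s_{ij},t_{ij})\in\Z^2$ by
\[
\epsilon_{ii}=(2,0),\quad \epsilon_{i+1,i}=(-2,0)\quad(i<k),\qquad \epsilon_{kk}=(2,-1),\qquad \epsilon_{ij}=(0,0)\text{ otherwise}.
\]
Put $q_{ij}=q_{\bar\imath\bar\jmath}=q^{s_{ij}}$ and $q_{i\bar\jmath}=q_{\bar\imath j}=q^{t_{ij}}$. The algebra $U_q(\mathfrak b)$ is generated by elements $E_i$ and commuting invertible elements $K_i$, for $i\leq2k$. The relations are $K_iE_j=q_{ij}E_jK_i$ and
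\[
E_iE_j=E_jE_i\quad(|i-j|>1),\qquad E_i^2E_j-(1+q^2)q_{ij}E_iE_jE_i+q^2q_{ij}^2E_jE_i^2=0\quad(|i-j|=1).
\]
The coproduct is given by the formulas in Theorem A. We have $q_{ii}=q^2$, and $q_{ij}q_{ji}=q^{-2}$ for $|i-j|=1$, so this is a diagonal twist \cite{Res90} of the usual Borel algebra. The $*$-structure is that of the quasi-split form $\mathfrak{su}(k+1,k)$.

\subsection{Letters}

We work on spaces $L^2(\R^d)\otimes\C^m$. Let $V$ be the real span of the position and momentum operators, with the symplectic form $\omega$ given by $e^{itv}we^{-itv}=w-t\omega(v,w)$. For a subspace $V'$, let $N(V')$ be the von Neumann algebra generated by the $e^{iv}$ with $v\in V'$.

Let $\Ga_d$ be the span of the functions $e^{p(x)}$, where $p$ is a complex quadratic polynomial whose quadratic part has negative definite real part. Put $\D=\Ga_d\otimes\C^m$. A \emph{monomial} is an operator $e^v\otimes p$ on $\D$, with \emph{exponent} $v\in V$ and $p\in M_m(\C)$. A \emph{Laurent polynomial} is a finite sum of monomials. Laurent polynomials form a $*$-algebra on $\D$. We write $P^*$ for the adjoint in this algebra and $\ol P$ for the closure.

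For $P=e^v\otimes p$, $P'=e^{v'}\otimes p'$ and $s,t\in\Z$, we say that the pair has \emph{type} $\ty{P}{P'}=(s,t)$ if
\[
\omega(v,v')=(s+t)h/2,\qquad pp'=q^{(s-t)/2}p'p,\qquad pp'^*=q^{(t-s)/2}p'^*p .
\]
Then $PP'=q^sP'P$ and $PP'^*=q^tP'^*P$, and we put $P\star P'=q^{-s/2}PP'$. The type is antisymmetric and additive under products. Taking the adjoint of either argument exchanges $s$ and $t$.

\begin{Def}
A \emph{complex letter} is a monomial $e^v\otimes u$ with $u$ unitary and $u^{2n}=1$.

An \emph{oscillator letter} is a monomial $X=e^v\otimes\sa$ for which there is a selfadjoint matrix $\sm$, with spectrum in $\{-\nu,1-\nu,\dots,\nu\}$, such that
\[
\sa\sm=(\sm+1)\sa,\qquad \sa\sa^*=2\cos\big(h(\sm+\tfrac12)\big),\qquad \sa^*\sa=2\cos\big(h(\sm-\tfrac12)\big).
\]
We then put $Z=Z(X)=e^{2v}\otimes q^{\sm}$.
\end{Def}

An oscillator letter satisfies $X^n=0$ and
\begin{equation}\label{EqOsc}
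XX^*=q^{1/2}Z+q^{-1/2}Z^*,\qquad X^*X=q^{-1/2}Z+q^{1/2}Z^*,\qquad \ty XZ=(1,-1).
\end{equation}
The matrix $\sa$ determines $\sm$ and generates a copy of $M_n(\C)$. If $\ty PX=(s,t)$, then $\ty PZ=(s+t,s+t)$. We will use the following immediate facts without comment.
\begin{itemize}
\item If $P,P'$ are complex letters with $\ty P{P'}\in2\Z^2$, then $P\star P'$ is a complex letter.
\item If $X$ is an oscillator letter, then so is $X^*$, with $-\sm$ in place of $\sm$. So is $X(e^w\otimes u)$, for any unitary $u$ commuting with $\sm$.
\end{itemize}

\begin{Def}
Let $\mathbf i=(i_1,\dots,i_N)$ be a word in $\{1,\dots,k\}$. A \emph{Feigin system} for $\mathbf i$ is a sequence $X=(X_1,\dots,X_N)$ with
\[
\ty{X_b}{X_a}=\epsilon_{i_bi_a},\qquad a<b,
\]
where $X_a$ is a complex letter if $i_a<k$ and an oscillator letter if $i_a=k$. For $i\leq k$ we put
\[
E_i(X)=\sum_{i_a=i}X_a,\qquad E_{\bar\imath}(X)=E_i(X)^*.
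\]
\end{Def}

Braid moves on words refer to the Coxeter group of type $B_k$ in which $k-1$ and $k$ are joined by the double edge.

\begin{Theorem}\label{TheoBraid}
Let $X$ be a Feigin system for $\mathbf i$, and let $\mathbf i'$ arise from $\mathbf i$ by braid moves inside a block of consecutive positions. There are a Feigin system $Y$ for $\mathbf i'$, equal to $X$ outside the block, and a unitary $U$ with
\[
U\ol{E_i(X)}U^*=\ol{E_i(Y)},\qquad i\leq2k .
\]
If $V'$ is the span of the exponents in the block, then the new exponents lie in $V'$ and $U\in N(V')\otimes M_m(\C)$. Suppose that a monomial $P$ has a type with each $X_a$ in the block, depending only on $i_a$. Then the same rule gives its types with the new letters, and both tensor factors of $P$ commute with $U$.
\end{Theorem}

\subsection{The model}

Consider on $\R^k\times\Z^k$ the bicharacter
\[
\beta((x,x'),(y,y'))=\prod_{i,j}q^{-(s_{ij}+t_{ij})x_iy_j/2}\,q^{(s_{ij}-t_{ij})x_i'y_j'/2}.
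\]
Let $\Gamma$ and $\Gamma'$ be the quotients by its left and right kernels. The matrix $(s_{ij}+t_{ij})$ is triangular and invertible. Hence each of these groups is the product of $\R^k$ with a finite group, and $\beta$ puts them in duality. A \emph{$\Gamma$-family} is a family of monomials $K_i=e^{\kappa_i}\otimes u_i$, $i\leq k$, for which
\[
K(x,x')=\prod_ie^{ix_i\kappa_i}\otimes u_i^{x_i'}
\]
is a unitary representation of $\Gamma$. A $\Gamma'$-family $L_i=e^{\lambda_i}\otimes v_i$ is defined likewise. For $i<k$, both $K_i$ and $L_i$ are complex letters. This is the purpose of the twist.

The Weyl representation on $\Hs^{(0)}=L^2(\Gamma)$ gives families with $\ty{K_i^{(0)}}{L_j^{(0)}}=\epsilon_{ij}$. For $i<k$, let $\Hs^{(i)}=L^2(\R)\otimes\C^{2n}$ and $X^{(i)}=e^x\otimes\mathrm{diag}(1,q,\dots,q^{2n-1})$, where $x$ is the position operator. Let $X^{(k)}=e^x\otimes\sa$ be an oscillator letter on $\Hs^{(k)}=L^2(\R)\otimes\C^n$. On each $\Hs^{(i)}$ there are commuting families $K^{(i)},L^{(i)}$ with
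\[
\ty{K_j^{(i)}}{X^{(i)}}=\epsilon_{ji},\qquad \ty{X^{(i)}}{L_j^{(i)}}=\epsilon_{ij}.
\]
Their exponents are multiples of the momentum. Their matrix parts are powers of the cyclic shift if $i<k$, and of $q^{(\sm+\nu)/2}$ if $i=k$.

Take the reduced word
\[
\mathbf i_0=(k)(k-1,k,k-1)\cdots(1,2,\dots,k,\dots,2,1)
\]
for the longest element. It has length $N=k^2$. On $\Hs=\Hs^{(i_1)}\otimes\dots\otimes\Hs^{(i_N)}\otimes\Hs^{(0)}$, let $K_j$ and $L_j$ be the tensor products of the above families, and put
\[
X_a=K_{i_a}^{(i_1)}\otimes\dots\otimes K_{i_a}^{(i_{a-1})}\otimes X^{(i_a)}\otimes1\otimes\dots\otimes1 .
\]
This is a Feigin system for $\mathbf i_0$, and
\begin{equation}\label{EqTypes}
\ty{K_i}{X_a}=\epsilon_{ii_a},\qquad\ty{X_a}{L_j}=\epsilon_{i_aj},\qquad\ty{K_i}{L_j}=\epsilon_{ij}.
\end{equation}
Write $E_i=E_i(X)$, $K_{\bar\imath}=K_i^*$ and $L_{\bar\imath}=L_i^*$. The operators in Theorem A are the closures of these, and $M$ is generated by the $\ol{E_i}$ and $\ol{K_i}$. Let $x_a$ be the exponent of $X_a$, and put
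\[
V_1=\mathrm{span}\{x_a,\kappa_i\},\qquad V_2=\mathrm{span}\{x_a,\lambda_i\}.
\]

\begin{Theorem}\label{TheoGen}
We have $M=N(V_1)\otimes\mathfrak F$, where $\mathfrak F$ is the $*$-algebra generated by the matrix parts of the $X_a$ and the $K_i$.
\end{Theorem}

\section{Closures of Laurent polynomials}

For $w_1,\dots,w_l\in V$ put $s_\varepsilon=\prod_je^{-\varepsilon w_j^2}$. This operator preserves $\D$ and tends strongly to $1$ as $\varepsilon\to0$. Moving $e^v$ through it replaces each $w_j$ by $w_j+i\omega(v,w_j)$.

If the $w_j$ form a basis of $V$, then $s_\varepsilon$ is the integral of the Weyl operators against a Gaussian function on $V$. Hence $e^vs_\varepsilon$ and $s_\varepsilon e^v$ extend to Hilbert--Schmidt operators for all $v$. The same holds if the factors have different widths. It follows that $\D$ is a joint core for any finite set of operators $e^v$. Indeed, $s_\varepsilon\xi\to\xi$ in the joint graph norm, and $s_\varepsilon$ is bounded from the Hilbert space norm to that norm. In the same way, the algebraic tensor product of two spaces $\D$ is a joint core.

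Call a Laurent polynomial $P$ \emph{tame} if $\ol{P^*}=(\ol P)^*$. Monomials are tame. For $P$ tame and $T$ closed, we have
\begin{equation}\label{EqSandwich}
P\subseteq T\ \text{ and }\ P^*\subseteq T^*\quad\Longrightarrow\quad T=\ol P .
\end{equation}

Let $0\neq w\in V$. Call a unitary $U=\phi(w)$ \emph{admissible} if the matrix functions $\phi^{\pm1}(y)$ are meromorphic on $\C$, holomorphic for $|\mathrm{Im}\,y|<h$, and bounded by $e^{c|y|}$ for $|\mathrm{Im}\,y|\leq h$ and $|y|$ large. Call a monomial with exponent $v$ \emph{short} if $|\omega(v,w)|\leq h$. An identity is \emph{formal} if it holds in the algebra generated by the monomials and the meromorphic matrix functions of $w$, subject to the rule
\begin{equation}\label{EqShift}
e^v\psi(w)=\psi(w+i\omega(v,w))e^v .
\end{equation}

\begin{Lem}\label{LemClosure}
Let $U$ be admissible, and let $P,P'$ be sums of short monomials with $PU=UP'$ formally. Then $\ol P=U\ol{P'}U^*$ and $\ol{P^*}=U\ol{P'^*}U^*$.
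\end{Lem}
\begin{proof}
Let $\psi$ be holomorphic near the closed strip $|\mathrm{Im}\,y|\leq h$ and of at most exponential growth on it. Let $e^v$ be short and $\xi\in\D$. The function
\[
t\mapsto e^{itv}\psi(w)\xi=\psi(w-t\omega(v,w))e^{itv}\xi
\]
extends continuously to $-1\leq\mathrm{Im}\,t\leq0$, and holomorphically to the interior. So $\psi(w)\xi$ is in the domain of $e^v$, and \eqref{EqShift} holds on $\xi$.

The function $\phi$ has finitely many poles $y_j$ on the lines $\mathrm{Im}\,y=\pm h$. List them with multiplicity and put
\[
\chi_\varepsilon(y)=\prod_j\frac{y-y_j}{y-y_j-i\varepsilon\,\mathrm{Im}\,y_j}.
\]
On the closed strip we have $|\chi_\varepsilon|\leq1$, and $\chi_\varepsilon\to1$ away from the $y_j$. The first paragraph applies to $\chi_\varepsilon$ and to $\phi\chi_\varepsilon$. As $\D$ is a joint core, $U\chi_\varepsilon(w)\xi$ lies in the domain of $\ol P$. The formal identity gives
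\[
\ol PU\chi_\varepsilon(w)\xi=U\ol{P'}\chi_\varepsilon(w)\xi .
\]
By \eqref{EqShift} and dominated convergence, the right side tends to $UP'\xi$. Hence $U\ol{P'}U^*\subseteq\ol P$. The same argument with $U^{-1}$ gives the other inclusion. Finally, $P^*U=UP'^*$ also holds formally.
\end{proof}

\section{Quantum exponentials}

Let $\varphi_b$ be Faddeev's quantum dilogarithm with $b^2=1/n$, and put $G(e^y)=\varphi_b(y/2\pi b)^{-1}$. We use the following properties, for which see \cite{FKV01} or \cite[Section 2]{SS18}. As a function of $y$, $G$ is meromorphic and has no zeros or poles for $|\mathrm{Im}\,y|<\pi+h$. The functions $G^{\pm1}$ grow at most exponentially along horizontal strips. Furthermore,
\begin{equation}\label{EqG}
G(qx)=(1+x)G(q^{-1}x),\qquad \ol{G(x)}\,G(\bar x)=1,\qquad G(x)=1+\frac{x}{q-q^{-1}}+o(x)\quad(x\to0).
\end{equation}
We also need the polynomial
\[
g(x)=\sum_{j<n}g_jx^j,\qquad g_0=1,\qquad q^{j-1}(q^j-q^{-j})g_j=g_{j-1}.
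\]
Modulo $x^n$ it satisfies the first equation in \eqref{EqG}. Its inverse modulo $x^n$ has the coefficients
\begin{equation}\label{EqgBar}
\ol{g_j}=(-1)^jq^{j^2-j}g_j ,
\end{equation}
because the product of the two polynomials is invariant under $x\mapsto q^2x$.

\subsection{Complex letters}

For a complex letter $S=e^w\otimes e^{i\theta}$ with $-\pi\leq\theta\leq\pi$, put
\[
\Theta(S)=G(e^{w+i\theta})G(e^{w-i\theta}).
\]
This is the kind of quantum exponential used in \cite{Wor01}. The values at $\theta=\pi$ and $\theta=-\pi$ agree. So $\Theta(S)=\Theta(S^*)$ is a well-defined admissible unitary. Formally we have
\begin{equation}\label{EqRuleC}
\begin{aligned}
\Theta(S)^{-1}P\,\Theta(S)&=P+P\star S&&\text{if }\ty PS=(2,0),\\
\Theta(S)P\,\Theta(S)^{-1}&=P+P\star S&&\text{if }\ty PS=(-2,0).
\end{aligned}
\end{equation}
Indeed, $P$ shifts $w$ by $\pm ih$ and $\theta$ by $\pm h$, and any two adjacent angles can be represented in $[-\pi,\pi]$. Thus $w+i\theta$ is shifted by $\pm2ih$, while $w-i\theta$ is fixed. Now apply \eqref{EqG}.

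\subsection{Oscillator letters}

Let $A=e^w\otimes p$ and $C=e^{2w}\otimes q^\mu$, where $\mu$ is selfadjoint with integer spectrum in $[1-n,n-1]$. We call $(A,C)$ a \emph{spin pair} if
\[
p\mu=(\mu+2)p,\qquad AA^*-A^*A=(q-q^{-1})(C-C^*).
\]
Then $C$ is a complex letter and $\ty AC=(2,-2)$. We use the logarithms $2w\pm ih\mu$ for $C$ and $C^*$.

\begin{Lem}\label{LemTheta}
For a spin pair, the formula
\[
\Theta(A):=g(A^*)G(C)g(A)=g(A)G(C^*)g(A^*)
\]
defines an admissible unitary.
\end{Lem}
\begin{proof}
We may treat $w$ as a real number. Put $B=A^*$. By induction,
\[
[A^j,B]=q^{j-1}(q^j-q^{-j})(CA^{j-1}-A^{j-1}C^*).
\]
Moreover $CA^{n-1}=A^{n-1}C^*$, since $A^{n-1}$ only connects $\mu=n-1$ to $\mu=1-n$. Hence $[g(A),B]=Cg(A)-g(A)C^*$, that is,
\begin{equation}\label{EqSimilar}
g(A)(B+C^*)=(B+C)g(A).
\end{equation}
The matrices $B+C$ and $B+C^*$ are triangular, with spectrum off the negative half-line. So $G$ can be applied to them, and the result is given by divided differences. From \eqref{EqG} and induction, $G[c,q^2c,\dots,q^{2j}c]=g_jG(c)$. Therefore
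\[
G(B+C)=g(B)G(C),\qquad G(B+C^*)=G(C^*)g(B).
\]
By \eqref{EqSimilar}, the two expressions for $\Theta(A)$ agree. By \eqref{EqG} and \eqref{EqgBar}, the adjoint of one is the inverse of the other. Finally, $|\mathrm{Im}(2y+ih\mu)|<\pi+h$ when $|\mathrm{Im}\,y|<h$, which gives admissibility.
\end{proof}

The analogue of \eqref{EqRuleC} is
\begin{equation}\label{EqRuleO}
\begin{aligned}
\Theta(A)^{-1}P\,\Theta(A)&=P+P\star A+P\star C&&\text{if }\ty PA=(2,0),\ \ty PC=(2,2),\\
\Theta(A)P\,\Theta(A)^{-1}&=P+P\star A+P\star C^*&&\text{if }\ty PA=(-2,0),\ \ty PC=(-2,-2).
\end{aligned}
\end{equation}
In the first case, $g(A^*)$ commutes with $P$, and $G(C)$ turns $P$ into $P+P\star C$. Then $g(A)$ turns $P$ into $P+P\star A$ and commutes with $P\star C$. The second case follows in the same way from the other expression for $\Theta(A)$.

\subsection{Adding two letters}

\begin{Lem}\label{LemMerge}
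The following identities hold formally, and all monomials in them are short.
\begin{enumerate}
\item Let $X,X'$ be complex letters with $\ty{X'}X=(2,0)$, and put $S=X\star X'^{-1}$. Then
\[
\Theta(S)^{-1}X'\Theta(S)=X+X'.
\]
\item Let $X,X'$ be oscillator letters with $\ty{X'}X=(2,-1)$, and write $Z=Z(X)$, $Z'=Z(X')$. Then
\[
A=q^{-3/2}XX'^*Z'^{-1},\quad C=Z\star Z'^{-1}\qquad\text{and}\qquad \wt A=q^{-3/2}Z^{*-1}X^*X',\quad\wt C=Z^{-1}\star Z'
\]
are spin pairs, and
\[
\Theta(A)^{-1}X'\Theta(A)=X+X'=\Theta(\wt A)X\Theta(\wt A)^{-1}.
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) is a case of \eqref{EqRuleC}. In (2) we have $\mu=\sm-\sm'$, and \eqref{EqOsc} gives
\begin{align*}
AA^*&=q^{-1}(q^{1/2}Z+q^{-1/2}Z^*)(q^{1/2}Z'^{-1}+q^{-1/2}Z'^{*-1}),\\
A^*A&=q^{-1}(q^{-1/2}Z+q^{1/2}Z^*)(q^{-1/2}Z'^{-1}+q^{1/2}Z'^{*-1}).
\end{align*}
So $(A,C)$ is a spin pair. The letter $X'$ commutes with $A^*$. It shifts $2w$ by $ih$ and $\mu$ by $-1$, so it commutes with $G(C)$. Next, $[X',A]=(q-q^{-1})X$ and $XA=q^2AX$. Hence
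\[
[X',A^j]=q^{j-1}(q^j-q^{-j})A^{j-1}X .
\]
Since $A^{n-1}X=0$, we get $X'g(A)=g(A)(X+X')$. This proves the first identity.

All relations used are preserved if one reverses products and exchanges $X\leftrightarrow X'$ and $Z\leftrightarrow Z'^*$. This sends $A$ to $\wt A$ and $C$ to $\wt C^*$. By Lemma \ref{LemTheta} it sends $\Theta(A)$ to $\Theta(\wt A)$, and the remaining claims follow. Both letters shift $w$ by $\pm ih/2$, so they are short.
\end{proof}

Give a letter of index $i$ the degree $\alpha_i\in\Z^{2k}$ and its adjoint the degree $\alpha_{\bar\imath}$. Give $Z$ and $Z^*$ the degree $\alpha_k+\alpha_{\bar k}$. Then $S,A,C,\wt A,\wt C$ have degree zero. Hence a monomial which has the same type with $X$ and with $X'$ commutes with the unitaries of Lemma \ref{LemMerge}.

\begin{Cor}\label{CorTame}
For every Feigin system $X$, the $E_i(X)$ are tame.
\end{Cor}
\begin{proof}
By Lemmas \ref{LemMerge} and \ref{LemClosure}, a unitary conjugation removes the first term of $E_i(X)$ and of its adjoint. Repeat this until one monomial is left.
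\end{proof}

\section{Braid moves}

We prove Theorem \ref{TheoBraid}. It suffices to treat one move, with positions numbered from $1$. In each case below, the new letters have the degree belonging to their index, and the arguments of the quantum exponentials have degree zero. This gives the claim on the monomials $P$. That claim applies in particular to the letters outside the block, which we may therefore ignore. If the two indices are not adjacent, we exchange the letters and take $U=1$.

\subsection{The move $(i,i+1,i)\to(i+1,i,i+1)$, for $i+1<k$}

Put $S=X_1\star X_3^{-1}$, so that $\ty{X_3}S=(2,0)$ and $\ty{X_2}S=(-2,0)$. Then $Y=(X_2,X_3,X_2\star S)$ is a Feigin system for the new word. By \eqref{EqRuleC}, conjugation by $U=\Theta(S)$ sends $X_1+X_3$ to $Y_2$ and $X_2$ to $Y_1+Y_3$. Now apply Lemma \ref{LemClosure}.

\subsection{The move $(k-1,k,k-1,k)\to(k,k-1,k,k-1)$}

Let $(A,C)$ be the first spin pair of $(X_2,X_4)$ in Lemma \ref{LemMerge}. Put $D=C^*$, $S=X_1\star X_3^{-1}$ and $Z_a=Z(X_a)$. Then $X_1$ has type zero with $A$ and $D$, and $X_4$ has type zero with $S$. By additivity,
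\begin{equation}\label{EqTable}
\begin{gathered}
\ty{X_3}A=\ty AS=(-2,0),\qquad\ty{X_3}D=\ty DS=(-2,-2),\\
\ty{X_3}S=\ty{X_4}D=(2,0),\qquad\ty AD=(-2,2).
\end{gathered}
\end{equation}

By Lemma \ref{LemMerge} and \eqref{EqRuleO}, conjugation by $\Theta(A)$ gives
\[
X_2+X_4\mapsto X_4,\qquad X_1+X_3\mapsto X_1+X_3+X_3\star A+X_3\star D .
\]
We have $\ty{X_3\star A}S=(0,0)$ and $\ty{X_3\star D}{S^*}=(-2,0)$. So conjugation by $\Theta(S)$ fixes $X_4$ and sends the second expression to
\begin{equation}\label{EqMiddle}
X_3+X_3\star A+X_3\star D+(X_3\star D)\star S^* .
\end{equation}

Now define
\[
Y_1=X_4,\qquad Y_2=X_3\star D,\qquad Y_3=Z_4^*X_2Z_4^{-1}Z_4^*Z_2^{*-1},\qquad Y_4=Y_2\star S^* .
\]
Then $Y_2$ and $Y_4$ are complex letters, and $Y_3$ is an oscillator letter with the same $\sm$ as $X_2$. Adding the contributions of its five factors,
\[
\ty{Y_3}{Y_1}=(1,-1)+(-2,1)+(1,-1)+(1,-1)+(1,1)=(2,-1).
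\]
Let $(\wt A,\wt C)$ be the second spin pair of $(Y_1,Y_3)$. Using $Z_4^{*-1}X_4^*=qX_4^*Z_4^{*-1}$ and $X_2X_4^*=qX_4^*X_2$, we find
\[
\wt A=q^{-3/2}X_2X_4^*Z_4^{-1}Z_4^*Z_2^{*-1}=A\star D^{-1},\qquad\wt C=D^{-1}.
\]
By \eqref{EqTable}, $Y_2$ and $Y_4$ have type zero with $Y_1$. Their types with $Y_3$ therefore equal their types with $\wt A$, and we obtain
\begin{align*}
\ty{Y_3}{Y_2}&=(2,0)+(-2,2)-(2,2)=(-2,0),\\
\ty{Y_4}{Y_3}&=(2,0)+(0,2)-(2,2)=(0,0),\\
\ty{Y_4}{Y_2}&=\ty{S^*}{Y_2}=(2,0).
\end{align*}
So $Y$ is a Feigin system for the new word.

We have $\ty{Y_2}{\wt A}=(2,0)$ and $\ty{Y_2}{\wt C}=(2,2)$, and \eqref{EqMiddle} equals
\[
Y_2\star\wt C+Y_2\star\wt A+Y_2+Y_4 .
\]
By \eqref{EqRuleO}, conjugation by $\Theta(\wt A)$ sends this to $Y_2+Y_4$. By Lemma \ref{LemMerge}, it sends $X_4=Y_1$ to $Y_1+Y_3$. In each of the three steps all monomials are short. Hence Lemma \ref{LemClosure} proves the claim for
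\[
U=\Theta(\wt A)\Theta(S)\Theta(A).
\]

\subsection{The reverse moves}

Both substitutions can be solved for $X$. In the first one, $S=Y_3\star Y_1^{-1}$, $X_2=Y_1$, $X_3=Y_2$ and $X_1=X_3\star S$. In the second one,
\[
X_4=Y_1,\quad D=\wt C^{-1},\quad X_3=Y_2\star\wt C,\quad S^*=Y_4\star Y_2^{-1},\quad X_1=X_3\star S,\quad Z_2^*=qDZ_4^*,
\]
after which the formula for $Y_3$ yields $X_2$. Applied to any Feigin system $Y$ for the new word, these formulas produce letters of the right kind. Their types are computed additively from the types of $Y$, so they are the types of $X$ above. Thus every $Y$ comes from a Feigin system $X$, and $U^*$ gives the reverse move. This completes the proof of Theorem \ref{TheoBraid}. \qed

\section{Integrability}

\begin{proof}[Proof of Theorem \ref{TheoGen}]
The $\ol{E_i}$ are affiliated with $N(V_1)\otimes\mathfrak F$, since they are the closures of the operator sums of their terms. For the other inclusion, let $\Ac$ be the set of Laurent polynomials $P$ with
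\[
\langle\eta,uP\xi\rangle=\langle P^*\eta,u\xi\rangle,\qquad u\in M',\quad\xi,\eta\in\D .
\]
As $\D$ is invariant, $\Ac$ is a $*$-algebra. A tame $P$ lies in $\Ac$ if and only if $\ol P$ is affiliated with $M$. Hence $\Ac$ contains the $E_i$, and it contains the inverse of each of its invertible monomials.

We claim that all $X_a$ lie in $\Ac$. Define elements of $\Ac$ by
\[
P_1=E_1,\qquad P_j=P_{j-1}E_j-q_{j-1,j}E_jP_{j-1},\qquad j\leq2k .
\]
By induction, $P_j$ is a combination with non-zero coefficients of the products of one term from each of $E_1,\dots,E_j$, taken at increasing positions. The terms of $E_k$ and $E_{k+1}$ may also have the same position $a$, and their product is then replaced by $Z(X_a)$. Indeed, a new term at an earlier position cancels, one at a later position gives the factor $1-q^{-2}$, and $XX^*-q^{-1}X^*X=(q^{1/2}-q^{-3/2})Z$.

Let $a_1<\dots<a_k<b_{k-1}<\dots<b_1$ be the positions in the last bracket of $\mathbf i_0$. The index $1$ occurs nowhere else. So $P_{k+1},\dots,P_{2k}$ are invertible monomials, namely non-zero multiples of
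\[
X_{a_1}\cdots X_{a_{k-1}}Z(X_{a_k})X_{b_{k-1}}^*\cdots X_{b_i}^*,\qquad i=k,k-1,\dots,1 .
\]
Taking ratios shows $X_{b_i}\in\Ac$. Subtract these letters from the $E_i$ and run the recursion again. Now $P_j$ is a multiple of $X_{a_1}\cdots X_{a_j}$ for $j\leq k$, and it is invertible for $j<k$. Hence $X_{a_j}\in\Ac$. After subtracting these letters too, we are left with a word of the same shape in $2,\dots,k$. The claim follows by induction.

Thus all $X_a$, and all $Z(X_a)$ with $i_a=k$, are affiliated with $M$. Polar decomposition shows that $M$ contains $N(V_1)$ and $\mathfrak F$.
\end{proof}

The next lemma is the analogue of the non-degeneracy statement in \cite[Section 5]{DCJM26}.

\begin{Lem}\label{LemNonDeg}
We have $V=V_1\oplus V_2^\perp$.
\end{Lem}
\begin{proof}
By \eqref{EqTypes}, the vector $x_a-\lambda_{i_a}$ is orthogonal to all $\kappa_i$ and to all $x_b$ with $b>a$, but not to $x_a$. The matrix $(\omega(\kappa_i,\lambda_j))$ is invertible. So the pairing between $V_1$ and $V_2$ has a block triangular invertible matrix.
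\end{proof}

\section{The coproduct}\label{SecCoprod}

Fix $i\leq k$, and choose a reduced word for the longest element which starts with $i$. By Matsumoto's theorem and Theorem \ref{TheoBraid}, it has a Feigin system $Y$ on $\Hs$, related to $X$ by a unitary $U_i$. This system satisfies \eqref{EqTypes}, and $U_i$ commutes with the $K_j$ and $L_j$. Put
\[
F_i^0=L_i\star Y_1^{-1}\quad(i<k),\qquad F_k^0=q^{-3/2}L_kY_1^*Z(Y_1)^{-1},\qquad F_i=U_i^*\ol{F_i^0}U_i,\qquad F_{\bar\imath}=F_i^* .
\]
Then $F_i^0$ is a letter of the same kind as $Y_1$, and
\begin{equation}\label{EqF}
\ty{K_j}{F_i^0}=(0,0),\qquad\ty{L_j}{F_i^0}=\epsilon_{ij}.
\end{equation}
If $i_a=i$, then $X_a\otimes F_i^0$ is the monomial $S$ or $A$ which Lemma \ref{LemMerge} attaches to the pair $(X_a\otimes L_i,1\otimes Y_1)$. We write
\[
\Theta(X_a\otimes F_i)=(1\otimes U_i^*)\Theta(X_a\otimes F_i^0)(1\otimes U_i).
\]

Let $\mathsf E$ be the spectral measure on $\Gamma'$ with $K(x)=\int\beta(x,y)\,d\mathsf E(y)$, and put $\Kc=\int d\mathsf E(y)\otimes L(y)$. This unitary preserves the Gaussian vectors, and
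\[
\Kc^*(1\otimes K_i)\Kc=K_i\otimes K_i,\qquad\Kc^*(L_i\otimes L_i)\Kc=L_i\otimes1 .
\]
The operators $X_aK_{i_a}^{-1}$ and $K_iF_i$ commute with the $L_j$, and $X_aL_{i_a}^{-1}$ commutes with the $K_j$. Therefore
\begin{equation}\label{EqK}
\Kc^*(1\otimes X_a)\Kc=K_{i_a}\otimes X_a,\qquad\Kc^*(X_a\otimes L_{i_a})\Kc=X_a\otimes1,\qquad\Kc^*(K_i\otimes F_i)\Kc=1\otimes F_i .
\end{equation}
Define
\[
W=\Theta(X_1\otimes F_{i_1})\cdots\Theta(X_N\otimes F_{i_N})\,\Kc .
\]
By Theorem \ref{TheoGen}, the first leg of $W$ lies in $M$. The second leg lies in $N(V_2)\otimes M_m(\C)$.

\begin{Prop}\label{PropCoprod}
The formula $\Delta(x)=W^*(1\otimes x)W$ defines a coassociative coproduct on $M$ which satisfies Theorem A(1).
\end{Prop}
\begin{proof}
The formula for $\Delta(K_i)$ follows from \eqref{EqF}. For $0\leq a\leq N$, the sequence
\[
X^{[a]}=(X_1\otimes L_{i_1},\dots,X_a\otimes L_{i_a},1\otimes X_1,\dots,1\otimes X_N)
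\]
is a Feigin system. We claim that $\Ad\Theta(X_a\otimes F_{i_a})^*$ sends $\ol{E_j(X^{[a-1]})}$ to $\ol{E_j(X^{[a]})}$.

By Theorem \ref{TheoBraid}, conjugation by $1\otimes U_{i_a}$ replaces the last $N$ letters of both systems by $1\otimes Y$. By Lemma \ref{LemMerge}, $\Ad\Theta(X_a\otimes F_{i_a}^0)^*$ then adds $X_a\otimes L_{i_a}$ to $1\otimes Y_1$. It fixes every other letter, since that letter either precedes both of these or follows both. Lemma \ref{LemClosure} proves the claim.

Together with \eqref{EqK}, this shows that $\Delta(\ol{E_j})$ is the closure of the Laurent polynomial $E_j\otimes1+K_j\otimes E_j$. The latter comes from a Feigin system for $\mathbf i_0\mathbf i_0$, so it is tame. By \eqref{EqSandwich}, its closure is $\ol{E_j}\otimes1\dotplus\ol{K_j}\otimes\ol{E_j}$. In particular, $\Delta(M)\subseteq M\vt M$.

Both iterated coproducts of $\ol{E_j}$ extend $E_j\otimes1\otimes1+K_j\otimes E_j\otimes1+K_j\otimes K_j\otimes E_j$, and their adjoints extend its adjoint. They are equal by Corollary \ref{CorTame} and \eqref{EqSandwich}.
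\end{proof}

Choose $\lambda$ in the span of the $\lambda_j$ with $\omega(x_a,\lambda)=1$ for all $a$. Then
\begin{equation}\label{EqScale}
e^{it\lambda}F_ie^{-it\lambda}=e^{-t}F_i .
\end{equation}

\begin{Prop}\label{PropPent}
We have $(\Delta\otimes\id)(W)=W_{13}W_{23}$, so $W$ is a multiplicative unitary. Its first leg generates $M$.
\end{Prop}
\begin{proof}
By coassociativity, the unitary $T=(\Delta\otimes\id)(W)W_{23}^*W_{13}^*$ commutes with $1\otimes1\otimes M$. Its third leg thus commutes with $N(V_1)$ and with $N(V_2^\perp)$. By Lemma \ref{LemNonDeg}, it commutes with $e^{it\lambda}$. Conjugate the third leg by this operator and let $t\to\infty$. By \eqref{EqScale}, every factor $\Theta$ tends strongly to $1$. Hence $T=(\Delta\otimes\id)(\Kc)\Kc_{23}^*\Kc_{13}^*=1$.

Suppose $u$ is a unitary such that $u\otimes1$ commutes with $W$. Then $u\otimes1$ commutes with $\Delta(M)$, so $u$ commutes with the $K_i$. It follows that $u\otimes1$ commutes with $E_i\otimes1$ in the sense of forms on Gaussian vectors. As $E_i$ is tame, $u\in M'$.
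\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Each $\Hs^{(i)}$ carries a $*$-representation of $U_q(\mathfrak b)$ on its Gaussian vectors. In it $E_i\mapsto X^{(i)}$, the other $E_j$ with $j\leq k$ act as zero, and $K_j\mapsto K_j^{(i)}$. For $i=k$, the Serre relations follow from \eqref{EqOsc}. The representation on $\D$ is a tensor product of these, with all $E_j$ zero on $\Hs^{(0)}$.

Let $p$ be a non-commutative polynomial with $p(E)=0$ on $\D$. Rescaling by the $K(x)$, we may assume that $p$ is homogeneous. The adjoint of $p(1\otimes\ol E)$ vanishes on a dense subspace, so $p(1\otimes\ol E)$ vanishes on its natural domain. Conjugating by $W$ gives $p(E\otimes1+K\otimes E)=0$ on the Gaussian vectors.

The part of degree one in the second leg is $\sum_i(\partial_ip)(E)K_i\otimes E_i$, where the $\partial_i$ are the usual skew derivations. The $E_i$ are linearly independent, so $(\partial_ip)(E)=0$. By induction, all iterated derivatives of $p$ of order $\deg p$ vanish. This says that $p$ is zero in the Nichols algebra of $(q_{ij})$, which is the nilpotent part of the small quantum group.
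\end{proof}

\section{Haar weights}

\subsection{Modularity}

Let $T$ be a unitary on $\Hs_1\otimes\Hs_2$, and $Q$ a non-singular positive operator on $\Hs_1$. We call $T$ \emph{$Q$-transposable} if there is a unitary $T_c$ on $\ol{\Hs_1}\otimes\Hs_2$ with
\begin{equation}\label{EqTransp}
(\omega_{Q\xi,\eta}\otimes\id)(T)=(\omega_{\ol{Q\eta},\bar\xi}\otimes\id)(T_c)
\end{equation}
for all $\xi,\eta$ in a core of $Q$. This holds if there are a unitary $T'$ and a $*$-anti-automorphism $\rho$ of $\mathcal B(\Hs_1)$ with
\begin{equation}\label{EqAntip}
(\rho\circ\Ad Q\otimes\id)(T)=T'
\end{equation}
in the sense of forms on such a core. Indeed, $\rho^{-1}$ followed by transposition is a $*$-isomorphism, and we apply it to the first leg of $T'$ to get $T_c$.

Define $\Kc^{(i)}$ on $\Hs^{(i)}\otimes\Hs$ like $\Kc$, but from the families $K^{(i)}$ and $L$. For $i\geq1$ it is a function of $K_i^{(i)}$ and $L_i$ only. Let $Q^{(i)}$ be the exponential of the multiple of the momentum for which $\Ad(Q^{(i)})^{it}$ multiplies $X^{(i)}$ by $e^{ht}$.

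\begin{Lem}\label{LemRankOne}
For $1\leq i\leq k$, the unitary $W^{(i)}=\Theta(X^{(i)}\otimes F_i)\Kc^{(i)}$ is $Q^{(i)}$-transposable.
\end{Lem}
\begin{proof}
The case $i=k$ is proved in Appendix \ref{SecApp}. Let $i<k$, and put $a=K_i^{(i)}$ and $b=X^{(i)}$. These form an irreducible admissible pair in the sense of \cite[Definition 3.1]{VD01}. By \cite{Wor01,VD01}, the formulas $\Delta(a)=a\otimes a$ and $\Delta(b)=a\otimes b\dotplus b\otimes1$ make $\mathcal B(\Hs^{(i)})$ a locally compact quantum group. Its antipode is $R\tau_{-i/2}$, with $\tau_t(a)=a$ and $\tau_t(b)=e^{2ht}b$. So $\tau_{-i/2}=\Ad Q^{(i)}$.

The proofs of Propositions \ref{PropCoprod} and \ref{PropPent} apply unchanged to a single complex letter, with $\Gamma=\R\times\Z/2n\Z$. The pair $(L_i,F_i)$ is admissible by \eqref{EqF}, and all admissible pairs are quasi-equivalent by the Stone--von Neumann theorem. Hence $W^{(i)}$ is a unitary corepresentation of this quantum group. The antipode sends each slice of a unitary corepresentation to the corresponding slice of its adjoint \cite{Wor96}. This is \eqref{EqAntip} with $\rho=R$.
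\end{proof}

Put $Q=Q^{(i_1)}\otimes\dots\otimes Q^{(i_N)}\otimes1$ and $\widehat Q=e^{h\lambda}$.

\begin{Prop}\label{PropMod}
The unitary $W$ is $Q$-transposable and commutes with $Q\otimes\widehat Q$.
\end{Prop}
\begin{proof}
The unitary $\Kc$ is the product of the $\Kc^{(i)}$ over the tensor factors of the first leg. The last identity in \eqref{EqK} holds for each of them. Hence
\[
W=W^{(i_1)}_{1\bullet}\cdots W^{(i_N)}_{N\bullet}\,\Kc^{(0)}_{0\bullet},
\]
where $\bullet$ denotes the second copy of $\Hs$. The last factor is $1$-transposable, as its first leg is commutative. On product vectors, a slice of $W$ is the ordered product of the slices of the factors. So the ordered product of their unitaries $T_c$ satisfies \eqref{EqTransp}.

Finally, $\Ad Q^{it}$ fixes the $K_j$ and multiplies every $X_a$ by $e^{ht}$. This is compensated by \eqref{EqScale}.
\end{proof}

\subsection{The invariant weights}

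\begin{Theorem}
The pair $(M,\Delta)$ is a locally compact quantum group.
\end{Theorem}
\begin{proof}
Let $y=\prod_je^{-w_j^2}$ for a basis $(w_j)$ of $V_2^\perp$. This operator has dense range, and it commutes with $\widehat Q$ and with the second leg of $W$. Using the Hilbert--Schmidt norm, define a normal faithful weight on $M$ by
\[
\varphi(x^*x)=\|xy\widehat Q\|_2^2 .
\]
Form $s_\varepsilon\in M$ from a basis of $V_1$. By Lemma \ref{LemNonDeg}, $s_\varepsilon y\widehat Q$ is Hilbert--Schmidt. Since $s_\varepsilon\to1$ strongly, $\varphi$ is semifinite.

Let $\varphi(x^*x)<\infty$ and $\xi\in\D$. Choose an orthonormal basis $(\eta_j)$ in $\D$, and put
\[
W_j=(\omega_{\eta_j,\xi}\otimes\id)(W),\qquad C_j=(\omega_{\bar\xi,\bar\eta_j}\otimes\id)(W_c).
\]
By Proposition \ref{PropMod},
\[
W_j\widehat Q\subseteq\widehat Q\,(\omega_{Q\eta_j,Q^{-1}\xi}\otimes\id)(W)=\widehat QC_j .
\]
Since $\sum_jC_jC_j^*=\|\xi\|^2$, we get
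\[
\varphi\big((\omega_{\xi,\xi}\otimes\id)\Delta(x^*x)\big)=\sum_j\|xyW_j\widehat Q\|_2^2=\sum_j\|xy\widehat QC_j\|_2^2=\|\xi\|^2\varphi(x^*x).
\]
The left side is a lower semicontinuous quadratic form in $\xi$, so the equality extends to all $\xi\in\Hs$. Thus $\varphi$ is left invariant.

Propositions \ref{PropPent} and \ref{PropMod} say that $W$ is a modular multiplicative unitary. By \cite[Theorem 2.3]{SW01}, applied to the flip of $W^*$, there is a $*$-anti-automorphism $R$ of $M$ with $\Delta R=(R\otimes R)\Delta^{\mathrm{op}}$. Then $\varphi\circ R$ is right invariant.
\end{proof}

\section{The dual and the Drinfeld double}

\subsection{Proof of Theorem A(3)}

Let $W'$ be the regular corepresentation of $M$. As $W$ implements $\Delta$, we have $W_{12}W'_{13}=W'_{23}W_{12}W'^*_{23}$. So the tensor product of $W$ and $W'$ is a multiple of $W$. By Fell absorption, it is also a multiple of $W'$. We may therefore identify $\widehat M$ with the von Neumann algebra generated by the second leg of $W$, and then
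\begin{equation}\label{EqDualCop}
(\id\otimes\widehat\Delta)(W)=W_{13}W_{12}.
\end{equation}

Conjugation by the imaginary powers of the separate factors of $Q$ rescales the $X_a$ independently and fixes the $K_j$. Let $i_a=i$, and send the other letters to zero. This shows that $\Kc$ and $\Theta(tX_a\otimes F_i)$, for $t>0$, have their second legs in $\widehat M$. In the same limit, \eqref{EqDualCop} and \eqref{EqK} give $\widehat\Delta(L_j)=L_j\otimes L_j$ and
\begin{equation}\label{EqExpLaw}
\Theta(tX_a\otimes\widehat\Delta(F_i))=\Theta(tX_a\otimes1\otimes F_i)\,\Theta(tX_a\otimes F_i\otimes L_i).
\end{equation}

For both kinds of quantum exponential, \eqref{EqG} and dominated convergence give
\[
\lim_{t\to0}t^{-1}(\Theta(tA)-1)\xi=(q-q^{-1})^{-1}(A+A^*)\xi
\]
for $\xi$ in the domain of $e^w$. Moreover, $X_a$ and $X_a^*$ are linearly independent. So each element of $\widehat M'$ commutes with $F_i$ in the sense of forms on $U_i^*\D$. As $F_i^0$ is tame, $F_i$ is affiliated with $\widehat M$. Hence the $F_i$ and $L_i$ generate $\widehat M$.

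Differentiating \eqref{EqExpLaw} weakly shows that $\widehat\Delta(F_i)$ extends $1\otimes F_i+F_i\otimes L_i$ on the transported Gaussian vectors, and likewise for the adjoints. By \eqref{EqF}, the pair $(1\otimes F_i^0,F_i^0\otimes L_i)$ is a Feigin system. The formula for $\widehat\Delta(F_i)$ now follows from Corollary \ref{CorTame} and \eqref{EqSandwich}.

The commutation relations hold on $U_j^*\D$. Indeed, $F_j^0$ has type zero with all $Y_b$ for $b>1$. By direct computation for $j<k$, and by the proof of Lemma \ref{LemMerge} for $j=k$, it commutes with $Y_1^*$ and satisfies $[Y_1,F_j^0]=(q-q^{-1})L_j$. Taking adjoints gives the relations for $\bar\jmath$. \qed

\subsection{Proof of Corollary B}

By \cite[Theorem 5.3 and Section 8]{BV05}, the algebra $M\vt\widehat M$ with the coproduct $\sigma_{23}\circ\Ad W_{23}\circ(\Delta\otimes\widehat\Delta)$ is a locally compact quantum group. Here $\sigma$ is the flip. Its dual is generated by copies $\pi(M)$ and $\hat\pi(\widehat M)$ of our two quantum groups. If we put $W_{\pi2}=(\pi\otimes\id)(W)_{32}$ and $W_{1\hat\pi}=(\id\otimes\hat\pi)(W)_{13}$, then
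\begin{equation}\label{EqYB}
W_{\pi2}W_{12}W_{1\hat\pi}=W_{1\hat\pi}W_{12}W_{\pi2}.
\end{equation}
This is the integrated form of the Drinfeld--Jimbo relation $[E_i,F_j]=\delta_{ij}(q-q^{-1})(L_i-K_i)$, which is formally its term of order one in each of the first two legs.

For $y\in\Gamma'$, let $\alpha_y$ be the automorphism of $M$ implemented by $L(y)$ without its factor on $\Hs^{(0)}$. It fixes the $K_j$ and rescales the $X_a$, and $(\alpha_y\otimes\Ad L(y))(W)=W$.

In \eqref{EqYB}, send the $X_a$ in the first leg to zero. This shows that $W_{\pi2}$ commutes with $1\otimes L(y)\otimes\hat\pi(L(y))$. Sending instead the $F_i$ in the second leg to zero shows that $W_{1\hat\pi}$ commutes with $K(x)\otimes1\otimes\pi(K(x))$. Doing both shows that $\pi(K(x))$ and $\hat\pi(L(y))$ commute.

Put $\gamma=\Ad K(x)\circ\alpha_y$. It follows that conjugation by the group-like unitary $\pi(K(x))\hat\pi(L(y))$ replaces $W$ by $(\gamma\otimes\id)(W)$ in $W_{\pi2}$, and by $(\gamma^{-1}\otimes\id)(W)$ in $W_{1\hat\pi}$. This unitary is therefore central exactly when $\gamma$ fixes the $E_i$. These central group-like unitaries generate a closed central subgroup $\mathcal Z$. A central subgroup is normal, so the quotient is a locally compact quantum group by \cite[Section 2]{VV03}. \qed

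\section{Outlook}

\begin{enumerate}
\item Is $\widehat M$ given by a Feigin system for the transposed twist? This would provide one invariant core for all the $F_i$ together, which we have not constructed.
\item Which other diagonal twists of $U_q(\mathfrak{su}(k+1,k))$ can be integrated? Our letters require $K_i^n$ and $L_i^n$ to be selfadjoint for $i<k$.
\item It would be desirable to have a classical limit as $n\to\infty$ on the level of C$^*$-algebras, and to determine the Plancherel measure and the analogue of the discrete series.
\end{enumerate}

\appendix

\section{Proof of Lemma \ref{LemRankOne} for the oscillator letter}\label{SecApp}

Conjugating by $U_k$, we may replace $F_k$ by $F_k^0=e^w\otimes\sff$. Write $\sm'$ for the matrix $\sm$ of $\sff$. Write $X^{(k)}=e^x\otimes\sa$ and $L_k=e^{\lambda_k}\otimes v$, and put $r=e^x\otimes e^w$. Then
\[
\Theta=g(r\,\sa^*\otimes\sff^*)\,G(r^2q^{\sm}\otimes q^{\sm'})\,g(r\,\sa\otimes\sff)
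\]
is a function of $r$ with values in $M_n(\C)\otimes M_n(\C)$. Say that $p\in M_n(\C)$ has \emph{charge} $j$ if $p\sm=(\sm+j)p$. In each term of $\Theta$, the two legs have the same charge. Let $p\mapsto p^{\mathrm t}$ be the $*$-anti-automorphism of $M_n(\C)$ with $\sa^{\mathrm t}=\sa$ and $\sm^{\mathrm t}=-\sm$. It preserves charges.

\subsection*{Step 1: Fourier multipliers}

We regard functions of $r$ of at most polynomial growth in $r^{\pm1}$ as linear functionals on $\Ga_1$, in the variable $\log r$. Such a function is determined by its functional. Multiplication by powers of $r$ and the multipliers $r^s\mapsto q^{cs^2+c's}r^s$, for $c,c'\in\R$, preserve $\Ga_1$. So they act on functionals, with the commutation relations that one reads off on the $r^s$. For a function which is holomorphic and polynomially bounded in a sector, the multiplier $q^{c's}$ is analytic continuation to $q^{c'}r$, as long as one stays in the sector.

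The Fourier transforms of $\varphi_b^{\pm1}$ and the inversion formula (\cite{FKV01}, \cite[Sections 2.1 and 2.2]{SS18}) give the following fact:
\begin{equation}\label{EqFourier}
\text{the multiplier }z^s\mapsto q^{s^2-(n+1)s}z^s\text{ sends }G(z)\text{ to }G(z)^{-1}.
\end{equation}
For $p$ of charge $j$, define
\[
\Sc(r^sp\otimes p')=(-1)^jq^{3j^2/4+s^2/4-s}\,r^sp^{\mathrm t}\otimes p',\qquad(r^sp\otimes p')^\flat=q^{-3j/2-s/2}\,r^sp\otimes p' .
\]
These two operations commute. Comparing the multipliers at $(j,s)$ and $(j+1,s+1)$ gives
\begin{equation}\label{EqSRule}
\Sc\big(r\Phi^\flat(\sa\otimes1)\big)=-r(\sa\otimes1)\Sc(\Phi).
\end{equation}

\subsection*{Step 2: reduction to the identity $\Sc(\Theta)=\Theta^{-1}$}

Let $\kappa$ be the exponent of $K_k^{(k)}$, and $p_l$ the projection onto $\sm+\nu=l$. We have $\omega(\kappa,x)=\omega(\lambda_k,w)=h/2$ and $v\sff=q^{3/2}\sff v$. Moreover $\Kc^{(k)}=\Kc_1\Kc_0$, where
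\[
\Kc_1=e^{-2i\kappa\otimes\lambda_k/h},\qquad\Kc_0=\sum_lp_l\otimes v^{-l}.
\]
Let $\rho_1$ be the $*$-anti-automorphism of $\mathcal B(L^2(\R))$ with $\kappa\mapsto-\kappa$ and $x\mapsto x-\kappa$. It is implemented by an antiunitary which preserves $\Ga_1$. The Weyl relations give
\[
(\rho_1\circ\Ad Q^{(k)}\otimes\id)(r^s\Kc_1)=q^{s^2/4-s}\,\Kc_1^*r^s,\qquad s\in i\R .
\]
Between Gaussian vectors, the matrix coefficients of $\psi(r)\Kc_1$ and of $\Kc_1^*\psi(r)$ are integrals of $\psi$ against elements of $\Ga_1$. These elements are determined by the cases $\psi=r^s$. Hence the identity extends to all bounded $\psi$, with the multiplier acting as in Step 1.

Next put $\rho_0(p)=(upu^*)^{\mathrm t}$, where $u=\sum_l(-1)^lq^{3l^2/4}p_l$. For $p=p_{l-j}pp_l$, this is $(-1)^jq^{3j^2/4-3lj/2}p^{\mathrm t}$. It follows that, for $p,p'$ of charge $j$,
\[
(\rho_0\otimes\id)\big((p\otimes p')\Kc_0\big)=(-1)^jq^{3j^2/4}(1\otimes v^{1-n})\Kc_0^*(p^{\mathrm t}\otimes p').
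\]
With $\rho=\rho_1\otimes\rho_0$, we obtain
\[
(\rho\circ\Ad Q^{(k)}\otimes\id)(W^{(k)})=(1\otimes v^{1-n})\,\Kc^{(k)*}\Sc(\Theta).
\]
If $\Sc(\Theta)=\Theta^{-1}$, the right side is unitary and \eqref{EqAntip} holds.

\subsection*{Step 3: a recursion}

Put $d=q^{1/2}\sff^*q^{\sm'}$, acting in the second leg, and let $\sa$ act in the first. Then
\[
d\sff^*=q\sff^*d,\qquad d\sm'=(\sm'-1)d,\qquad d\sff^j=q^{-2j}\sff^jd+(1-q^{-2j})\sff^{j-1}.
\]
The last identity and $\sa^n=0$ give $d\,g(r\,\sa\otimes\sff)=g(q^{-2}r\,\sa\otimes\sff)(d+q^{-1}r\sa)$. Hence
\[
d\,\Theta=\Theta^\flat(d+q^{-1}r\sa).
\]
Invert this identity, or apply $\Sc$ to it and use \eqref{EqSRule}. We find that both $\Phi=\Theta^{-1}$ and $\Phi=\Sc(\Theta)$ satisfy
\[
\Phi^\flat d=(d+q^{-1}r\sa)\Phi .
\]
Let $\xi_0$ span the kernel of $\sff$ in $\C^n$. The vectors $d^j\xi_0$, for $j<n$, form a basis. So a solution $\Phi$ is determined by $\Phi(\,\cdot\otimes\xi_0)$.

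\subsection*{Step 4: the initial value}

The two expressions in Lemma \ref{LemTheta} give
\[
\Theta(\,\cdot\otimes\xi_0)=\sum_jg_jr^j\sa^{*j}G(r^2q^{\sm-\nu})\otimes\sff^{*j}\xi_0,\qquad
\Theta^{-1}(\,\cdot\otimes\xi_0)=\sum_j\ol{g_j}r^j\sa^{*j}G(r^2q^{\nu-\sm})^{-1}\otimes\sff^{*j}\xi_0 .
\]
We have $(\sa^{*j}\psi(\sm))^{\mathrm t}=\sa^{*j}\psi(-\sm-j)$. On $r^{j+2s}$ and in charge $-j$, the multiplier of $\Sc$ is
\[
(-1)^jq^{j^2-j}\cdot q^{s^2-(n+1)s}\cdot q^{(j+2\nu)s}.
\]
By \eqref{EqgBar}, the first factor turns $g_j$ into $\ol{g_j}$. By \eqref{EqFourier}, the other two turn $G(r^2q^{-\sm-j-\nu})$ into $G(r^2q^{\nu-\sm})^{-1}$. On the support of $\sa^{*j}$, both arguments have their phase in $[h-\pi,\pi-h]$, so Step 1 applies. Thus $\Sc(\Theta)$ and $\Theta^{-1}$ have the same initial value, and they are equal. \qed

\end{document}
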